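# Sparse Fourier transforms on all finite abelian groups: subquadratic time and optimal sample complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three results that hold on every finite abelian group of order $N$, with no dependence on the dimension. The coefficients carrying a $1/B$ fraction of a signal's energy can be found in time $\tilde O(B^{1+\gamma})$, for any fixed $\gamma>0$. A noise-robust $k$-sparse Fourier transform can be computed in time $\tilde O(k^{1.563})$; the previous exponents were $7/2$ for arbitrary noise and about $2$ without noise. Finally, the sample complexity of $\ell_\infty/\ell_2$ recovery with failure probability $\delta$ is $\Theta(\min\{N,k\log(N/\delta)\})$.

## 1. The problem and the best known results

Let $G=\mathbb Z_{q_1}\times\dots\times\mathbb Z_{q_d}$, with all $q_i\ge2$, have order $N$. Write
$$\mathbf e(t)=\exp(2\pi \mathrm it),\qquad \chi_\xi(x)=\mathbf e\Big(\sum_i\xi_ix_i/q_i\Big),\qquad \hat f(\xi)=\mathbb E_xf(x)\overline{\chi_\xi(x)}.$$
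Norms of functions use the uniform probability measure, and norms of coefficient vectors use counting measure. Let $\sigma_k(f)$ be the $\ell_2$ norm of $\hat f$ with its $k$ largest entries removed.

Given query access to a fixed $f:G\to\mathbb C$, a sparse Fourier transform must output, with probability at least $1-\delta$, a vector $z$ satisfying the $\ell_\infty/\ell_2$ guarantee
$$\|z-\hat f\|_\infty\le \frac{\sigma_k(f)}{\sqrt k}+\eta\|f\|_2. \tag{1}$$
Here $\eta$ is a precision parameter, usually $N^{-O(1)}$. As in [BKM+, CL], exact arithmetic and the evaluation of roots of unity have unit cost. The notation $\tilde O$ hides powers of the logarithms of $N$, $1/\delta$, $1/\eta$ and the sparsity.

Time $\tilde O(k)$ is known in fixed dimension [HIKP, Kap] and on $\mathbb Z_2^d$ [AZKK]. In fixed dimension, $O(k\log N)$ queries suffice [IK]. The fixed-dimension bounds grow exponentially with $d$. The best dimension-independent results I know are these.

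| Source | Groups | Guarantee | Queries | Time |
|---|---|---|---|---|
| Nakos–Song–Wang [NSW] | all | (1), given a tail estimate and polynomial signal-to-noise ratio | $O(k\log k\log N)$ | $\tilde O(N)$ |
| Bringmann et al. [BKM+], improving [KVZ] | $\mathbb Z_{2^a}^d$ | exactly sparse input | at most the time | $\tilde O(k^22^{8\sqrt{\log k\log\log N}})$ |
| [BKM+] | $\mathbb Z_{2^a}^d$ | $\ell_2/\ell_2$, if each head coefficient dominates the whole tail | nearly quadratic | $\tilde O(k^3)$ |
| Cheraghchi–Lyu [CL], Nov. 2026 | $\mathbb Z_{b^a}^d$, $b$ fixed | (1), given a tail estimate | $O(k\log k\log N)$ | $\tilde O(k^{7/2})$ |

Bringmann et al. identify a quadratic time barrier for their approach. Cheraghchi and Lyu also obtain $\ell_2/\ell_2$ recovery without a tail estimate. They ask to remove the factor $\log k$, to improve their $\varepsilon^{-2}$ accuracy dependence with $O(k)$-sparse output, and to handle large prime factors. Restricted isometry of random rows needs that factor $\log k$ in general [BLLMR, BIK].

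Call $\xi$ **$B$-heavy** for $f$ if $|\hat f(\xi)|\ge\|f\|_2/\sqrt B>0$. Finding the heavy frequencies is the Goldreich–Levin problem [GL, KM]. For general groups, Akavia, Goldwasser and Safra [AGS] solve it in time polynomial in $B$, $\log N$ and $\|f\|_\infty/\|f\|_2$. I know no earlier bound for general groups that is subquadratic in $B$.

## 2. New results

All algorithms below work on every $G$ and choose their queries nonadaptively. None is given any information about $f$ beyond its queries.

**Theorem 1 (heavy coefficients).** Fix $\gamma>0$. For $B\ge1$, using $\tilde O(B)$ queries and time $\tilde O(B^{1+\gamma})$, one can compute with probability at least $1-\delta$ a vector $z$ with $\|z-\hat f\|_\infty\le\|f\|_2/\sqrt B$.

The exponent is optimal up to $\gamma$, since the output may need $\Omega(B)$ nonzero entries. In particular, (1) is achievable in almost linear time under the promise $\|f\|_2\le k^{o(1)}\sigma_k(f)$.

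Let $\omega(1,2,1)$ be the exponent of multiplying an $n\times n^2$ by an $n^2\times n$ complex matrix. Uznański proves $\omega(1,2,1)\le25/8$ [Uz, Corollary 1.2]. An earlier published bound is $3.252$ [LU].

**Theorem 2 (subquadratic time).** Fix $\tau>\omega(1,2,1)/2$. For every $\eta>0$, guarantee (1) can be achieved with $\tilde O(k)$ queries in time $\tilde O(k^\tau)$. One may take $\tau=1.563$ by [Uz], or $\tau=1.627$ by [LU].

**Theorem 3 (sample complexity).** Let $N\ge4$, $1\le k\le N$ and $\delta\le1/10$.

- **(a)** Guarantee (1), even with $\eta=0$, can be achieved with $O(\min\{N,k\log(N/\delta)\})$ queries. For $0<\eta<1$, decoding takes time $O(N\log N\log(N/\delta)\log(2/\eta))$.
- **(b)** For $\delta=1/10$ and $0<\eta<1$, it can be achieved with $O(k\log N)$ queries in time $k^{O(\log\log k)}(\log N)^{O(1)}\log(2/\eta)$. If the $q_i$ are bounded, the first factor becomes $k^{O(1)}$.
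- **(c)** For $\eta=0$, every algorithm, even an adaptive one, needs $\Omega(\min\{N,k\log(N/\delta)\})$ queries.

Apply (1) with $\lceil k/\varepsilon\rceil$ in place of $k$. Lemma 2 below then gives a $2k$-sparse $z'$ with
$$\|z'-\hat f\|_2^2\le(1+20\varepsilon)\sigma_k(f)^2+20k\eta^2\|f\|_2^2.$$
So the accuracy dependence of the query bounds is $1/\varepsilon$.

**What is not proved.** Almost linear time at polynomial signal-to-noise ratio remains open. So does combining $O(k\log N)$ queries with time polynomial in $k\log N$ on all groups. The logarithmic factors in Theorems 1 and 2 are large.

**Sources of the method.** The starting point is the selection rule of Pan, Goda and Kritzer [PGK]: estimate Fourier coefficients on independent, randomly shifted random lattices, take medians, and keep the largest. This rule needs no knowledge of the signal's norm. It can therefore be applied recursively to restrictions of $f$, whose norms are unknown.

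We replace lattices by the pairwise independent cubes familiar from proofs of the Goldreich–Levin theorem. Our frequency tree follows [KM, AGS]. Three ideas used below appear in [CL]: testing the $L_1$ norm of a bucket at several sampling scales, reusing one fitting sample, and charging fresh samples to geometrically decreasing thresholds. The trimmed gradient step follows [BJK], and evaluation by matrix multiplication follows [NZ]. The main new ingredients are Lemmas 4, 5 and 7.

## 3. Tools

Medians of complex numbers are taken separately in the real and imaginary parts.

**Lemma 1.** Let $R$ be odd. If $R$ independent trials each fail with probability at most $1/16$, then a majority succeed except with probability $2^{-R}$. In particular, if success means estimating a number to within $t$, the median is then within $\sqrt2\,t$.

*Proof.* The failure probability is at most $2^R16^{-R/2}$. ∎

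**Lemma 2.** If $\|z-\hat f\|_\infty\le t$ and $z'$ keeps the $2k$ largest entries of $z$, then $\|z'-\hat f\|_2^2\le\sigma_k(f)^2+10kt^2$.

*Proof.* We may assume $2k\le N$. Let $S$ be the kept set and $H$ the positions of the $k$ largest entries of $\hat f$. Put $p=|H\setminus S|\le k$ and $\beta=\min_{S\setminus H}|\hat f|$. Then $|S\setminus H|\ge2p$, and $|\hat f|\le\beta+2t$ on $H\setminus S$. The squared error is at most
$$2kt^2+\sigma_k(f)^2+p(\beta+2t)^2-2p\beta^2\le\sigma_k(f)^2+10kt^2.\qquad∎$$

**Cubes.** A *cube* of size $2^m$ is the family of points $z_0+\sum_{i=1}^m\omega_iz_i$, indexed by $\omega\in\{0,1\}^m$. In a *random cube* the $z_i$ are independent and uniform. Its points are uniform and pairwise independent, because the difference of two of them is uniform and independent of $z_0$.

**The frequency tree.** The levels are the pairs $j=(i,t)$ with $1\le i\le d$ and $1\le2^t<q_i$, in lexicographic order, followed by a final level of singletons. At level $(i,t)$, the *cell* of $\xi$ is determined by
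$$c=(\xi_1,\dots,\xi_{i-1},\lfloor2^t\xi_i/q_i\rfloor),\qquad0\le\xi_i<q_i.$$
The cells form a tree with $O(\log N)$ levels, and each cell has at most two children.

The cells of level $j$ are the frequencies of the group
$$G_j=\mathbb Z_{q_1}\times\dots\times\mathbb Z_{q_{i-1}}\times\mathbb Z_{2^t}.$$
Define $\iota:G_j\to G$ by taking $0\le x_i<2^t$ and appending zeros. Put $\zeta(x)=\mathbf e(x_i/2^{t+1})$ and $\psi_c=\zeta\chi_c$, where $\chi_c$ is the character of $G_j$. At the final level, $G_j=G$, $\iota$ is the identity and $\zeta=1$.

For $y\in G$, define a function $f^y$ on $G_j$ and an operator $P_c$ by
$$f^y(x)=f(y+\iota x)\overline{\zeta(x)},\qquad P_cf(y)=\widehat{f^y}(c)=\mathbb E_{x\in G_j}f(y+\iota x)\overline{\psi_c(x)}.$$
By Parseval's identity, at each level
$$\sum_c\|P_cf\|_2^2=\mathbb E_y\|f^y\|_2^2=\|f\|_2^2.\tag{2}$$

The operator $P_c$ is a convolution; write $P_c(\xi)$ for its multiplier. At a leaf, $P_\xi f=\hat f(\xi)\chi_\xi$. At other levels, if $\xi\in c$, then $P_c(\xi)$ is the average of $\mathbf e(\vartheta x_i/2^t)$ for some $|\vartheta|\le1/2$. Summing the geometric series gives
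$$|P_c(\xi)|\ge2/\pi\qquad(\xi\in c).\tag{3}$$

## 4. Proof of Theorem 1

Fix an odd $R$ equal to a large constant multiple of $\log(NB/\delta)$. Every subroutine runs on a group of order at most $N$ with a budget $O(B)$. In this section $\tilde O$ hides powers of $R$, and "w.h.p." means except with probability $(NBR)^{O(1)}2^{-R}$. The recursion has constant depth, so a union bound over all calls and cells gives total failure probability at most $\delta$.

Call a set **$B$-cubical** if it is covered by $\tilde O(1)$ explicitly known cubes of size $\tilde O(B)$. Three closure properties hold:

- A union of $\tilde O(1)$ such sets is $B$-cubical.
- The sum of a $B_1$-cubical and a $B_2$-cubical set is $B_1B_2$-cubical.
- The map $\iota$ preserves the property. The image of a cube of size $2^m$ lies in $m+1$ translates of a cube, one for each possible carry in the last coordinate.

Let $\mathsf F(\theta)$ denote the following statement:

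> For every group and every $B$, a nonadaptive algorithm with a $B$-cubical query set runs in time $\tilde O(B^{1+\theta})$ and returns $\tilde O(B)$ frequencies, which w.h.p. include all $B$-heavy ones.

We prove $\mathsf F(1)$ and then repeatedly lower $\theta$.

### 4.1 Scanning one level

**Lemma 3.** Fix a level $j$ and a set $C$ of its cells, possibly all of them. Suppose that for each power of two $n<4B$ there is a nonadaptive procedure $\mathcal A_n$ on $G_j$ with $n$-cubical queries. Suppose it returns $\tilde O(n)$ cells, which w.h.p. include all members of $C$ that are $n$-heavy for its input.

Then, with $\tilde O(B/n)$ calls to each $\mathcal A_n$ and $B$-cubical queries, we can list $\tilde O(B)$ cells that w.h.p. include every $c\in C$ with $\|P_cf\|_1\ge\|f\|_2/\sqrt B>0$.

*Proof.* Choose $J$ with $2B\le2^J<4B$. For each $n=1,2,4,\dots,2^J$, draw $R$ random cubes in $G$ whose size is the least power of two that is at least $4(J+1)B/n$. Apply $\mathcal A_n$ to $f^y$ for every point $y$ of these cubes, using the same random choices in all these calls. Return the union of the outputs. The list size and query structure are as claimed.

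Fix $c$ as in the statement. Put $p(y)=|P_cf(y)|^2/\|f^y\|_2^2\in[0,1]$, with $0/0=0$. By Cauchy–Schwarz and (2),
$$\|f\|_2/\sqrt B\le\mathbb E_y\big[\sqrt{p(y)}\,\|f^y\|_2\big]\le(\mathbb Ep)^{1/2}\|f\|_2.$$
Thus $\mathbb Ep\ge1/B$. Pointwise, $p\le2^{-J}+\sum_n(2/n)\mathbf 1\{p\ge1/n\}$. Hence some $n$ satisfies
$$\Pr(p\ge1/n)\ge \frac{n}{4(J+1)B}.$$

For this $n$, let $X$ count the points of one cube with $p\ge1/n$. Then $\mathbb EX\ge1$. Pairwise independence gives $\mathbb EX^2\le\mathbb EX+(\mathbb EX)^2$, so $\Pr(X>0)\ge1/2$. Except with probability $2^{-R}$, the cell $c$ is therefore $n$-heavy for one of the sampled $f^y$. ∎

### 4.2 Folding

The mean square of a spiky function cannot be estimated from few samples. We use instead the interpolation norm
$$K_s(X)=\min_{X=u+w}\big(\|u\|_2/\sqrt s+\|w\|_1\big).$$
Take a random cube $(y_1,\dots,y_s)$ and independent random signs $\epsilon_t$. Define the *fold*
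$$X^\#(x)=\frac1s\sum_{t=1}^s\epsilon_tX(x+y_t).$$
Then $\mathbb E\|X^\#\|_2^2=\|X\|_2^2/s$ and $\|X^\#\|_1\le\|X\|_1$.

**Lemma 4.** With probability at least $1/24$, $\|X^\#\|_1\ge K_s(X)/5$.

*Proof.* Write $K=K_s(X)$. The dual norm of $K_s$ is $\max\{\sqrt s\|\cdot\|_2,\|\cdot\|_\infty\}$. So there is $\varphi:G\to[0,1]$ with $\mathbb E\varphi^2\le1/s$ and $\mathbb E\varphi|X|\ge K$.

Fix $x$, and put $a_t=X(x+y_t)$ and $\varphi_t=\varphi(x+y_t)$. Since $\mathbb E_\epsilon|\sum\epsilon_ta_t|^4\le3\|a\|_2^4$, Hölder's inequality gives $\mathbb E_\epsilon|\sum\epsilon_ta_t|\ge\|a\|_2/\sqrt3$. By Cauchy–Schwarz and $\varphi_t\le1$,
$$\|a\|_2\ge\sum_t|a_t|\varphi_t\Big(1+\sum_{t'\ne t}\varphi_{t'}^2\Big)^{-1/2}.$$
Given $y_t$, the inner sum has mean at most $1$, by pairwise independence. Jensen's inequality gives $\mathbb E\|a\|_2\ge sK/\sqrt2$.

Hence $Z=\|X^\#\|_1$ satisfies $\mathbb EZ\ge K/\sqrt6$. For the optimal decomposition we have $Z\le\|u^\#\|_2+\|w\|_1$, so $\mathbb EZ^2\le K^2$. The Paley–Zygmund inequality gives $\Pr(Z\ge\mathbb EZ/2)\ge1/24$. Finally, $2\sqrt6<5$. ∎

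### 4.3 Estimating many coefficients at once

Averaging over $B$ points separately for each of $B$ frequencies costs $B^2$. We factor the average into $D$ stages, and let frequencies in a sufficiently quiet cell share the early stages.

**Lemma 5.** Assume $\mathsf F(\theta)$. Fix an integer $D\ge2$ and put $\theta'=\theta(1-1/D)$. Given a list $C$ of frequencies, we can w.h.p. estimate every $\hat f(\xi)$, $\xi\in C$, to within $\|f\|_2/\sqrt B$ in time
$$\tilde O\big((|C|+B)B^{1/D}+B^{1+\theta'}\big).$$
The query set is $B$-cubical and depends on neither $f$ nor $C$.

*Proof.* Let $W$ be the least power of two such that $W\ge2^{11}D$ and $Q:=W^D\ge(46D4^D)^2B$. Then $Q=O(B)$. Put $s_i=W^{D-i}$.

*Step 1: find the loud cells.* For $1\le i<D$, call a cell $c$ *$i$-loud* if
$$K_{s_i}(P_cf)>\|f\|_2/\sqrt Q.$$
Fold $f$ with $s=s_i$. Folding commutes with $P_c$. By Markov's inequality, $\|f^\#\|_2\le7\|f\|_2/\sqrt{s_i}$ except with probability $1/49$. By Lemma 4, an $i$-loud cell therefore satisfies
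$$\|P_cf^\#\|_1>\frac{\|f\|_2}{5\sqrt Q}\ge\frac{\|f^\#\|_2}{35W^{i/2}}$$
with probability at least $1/24-1/49>1/48$.

Apply Lemma 3 to $f^\#$ at every level, with budget $35^2W^i$ and with $\mathcal A_n$ supplied by $\mathsf F(\theta)$. Repeat for $48R$ independent folds. This lists $\tilde O(W^i)$ cells, which w.h.p. include all $i$-loud cells.

A value of $f^\#$ costs $s_i$ values of $f$. So the time is $\tilde O(W^is_i+W^{i(1+\theta)})\le\tilde O(B^{1+\theta'})$, and the queries are $B$-cubical. Let $\mathcal L_i$ be the union of the lists for $1,\dots,i$. From now on, condition on these lists and on their correctness.

*Step 2: define the estimator.* For $\xi\in C$ and $i<D$, let $c_i$ be the first cell on the path from the root to $\xi$ that is not in $\mathcal L_i$. If there is none, let $c_i$ be the leaf $\xi$. Let $c_D$ be the leaf $\xi$.

For $i<D$, the cell $c_i$ is the root or a child of a member of $\mathcal L_i$. So it takes $\tilde O(W^i)$ values as $\xi$ varies. Since the lists are nested, $c_i$ determines $c_1,\dots,c_{i-1}$.

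Independently draw a uniform $y\in G$ and, for every $i\le D$ and every level $j$, a random cube $A_{i,j}$ of size $W$ in $G_j$. Let $j_i$ be the level of $c_i$. Put $P_i=P_{c_i}$ and
$$\tilde P_ih(x)=\frac1W\sum_{a\in A_{i,j_i}}h(x+\iota a)\overline{\psi_{c_i}(a)}.$$
Our estimate of $\hat f(\xi)$ is $Y/(\lambda\chi_\xi(y))$, or $0$ if $\lambda=0$, where
$$Y=(\tilde P_1\cdots\tilde P_Df)(y),\qquad\lambda=\prod_{i<D}\tilde P_i(\xi).$$

*Step 3: bound the error.* The operators $P_i$ and $\tilde P_i$ all commute and are contractions on $L_1$. Put $E_i=\tilde P_i-P_i$. The $E_i$ are independent, and by pairwise independence each multiplier of $E_i$ has mean square at most $1/W$. Hence, for fixed functions $u$ and $w$,
$$\mathbb E\|E_{i+1}\cdots E_Du\|_2^2\le\|u\|_2^2/s_i,\qquad\|E_{i+1}\cdots E_Dw\|_1\le2^D\|w\|_1.$$
It follows that, for every fixed $X$ and $0\le i<D$,
$$\mathbb E\|E_{i+1}\cdots E_DX\|_1\le2^DK_{s_i}(X).\tag{4}$$

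Now use the telescoping identity
$$\tilde P_1\cdots\tilde P_D=E_1\cdots E_D+\sum_{i=1}^D\tilde P_1\cdots\tilde P_{i-1}P_iE_{i+1}\cdots E_D.$$
The term $i=D$ contributes exactly $\lambda\hat f(\xi)\chi_\xi(y)$ to $Y$. Each of the other $D$ terms has mean absolute value at most $2^D\|f\|_2/\sqrt Q$:

- For $E_1\cdots E_D$, use (4) and $K_Q(f)\le\|f\|_2/\sqrt Q$.
- If $c_i\notin\mathcal L_i$, then $c_i$ is not $i$-loud. Use (4) with $X=P_if$.
- Otherwise $c_i$ is the leaf $\xi$. Then $P_if$ is a multiple of $\chi_\xi$, which $E_D$ annihilates.

By (3) and Chebyshev's inequality, every $|\tilde P_i(\xi)|$ is at least $2/\pi-1/8>1/2$, except with probability $64D/W\le1/32$. Markov's inequality now shows that the estimate has error at most $32D4^D\|f\|_2/\sqrt Q$ with probability at least $15/16$. Repeat Step 2 independently $R$ times and take medians. Lemma 1 and the choice of $Q$ give the required accuracy.

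*Step 4: compute the estimates.* There are $\tilde O(1)$ possible profiles $(j_1,\dots,j_D)$. For each one, query the array of $Q$ values of $f$ on $y+\sum_i\iota A_{i,j_i}$. These queries form a $B$-cubical set.

Treat the members of $C$ with the same profile together. For $i=1,\dots,D$ and each distinct $c_i$, compute the $W^{D-i}$ values of $\tilde P_1\cdots\tilde P_if$ on $y+\sum_{i'>i}\iota A_{i',j_{i'}}$. Starting from the array for $c_{i-1}$, or from the queried array when $i=1$, this costs $\tilde O(W^{D-i+1})$.

The total is $\tilde O(QW)$ for each $i<D$, and $\tilde O(|C|W)$ for $i=D$. Computing the numbers $\lambda$ also costs $\tilde O(|C|W)$. ∎

### 4.4 Lowering the exponent

*Ranking.* Suppose the coefficients of a function $h$ on a list $C$ are estimated to within $\|h\|_2/(4\sqrt n)$. Then the $4n$ largest estimates include every $n$-heavy member of $C$. Indeed, any frequency ranked at least as high as an $n$-heavy one has true modulus at least $\|h\|_2/(2\sqrt n)$, and there are at most $4n$ of those. Thus an estimator yields a procedure $\mathcal A_n$ for Lemma 3.

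*Descent.* If $\xi$ is $B$-heavy, then by (3) each cell $c\ni\xi$ satisfies
$$\|P_cf\|_1\ge|\widehat{P_cf}(\xi)|\ge\|f\|_2/\sqrt{3B}.$$
Start at the root. At each level, apply Lemma 3 with budget $3B$, fresh randomness, and $C$ equal to the children of the previous list. Every list has size $\tilde O(B)$, and w.h.p. the last one contains all $B$-heavy frequencies. It remains to choose the procedures $\mathcal A_n$.

*Base case.* Estimate each coefficient by the median of $R$ averages over random cubes of size $512n$. Chebyshev's inequality and Lemma 1 give the accuracy needed for ranking. A call to $\mathcal A_n$ costs $\tilde O(nB)$, so the descent costs $\tilde O(B^2)$. This proves $\mathsf F(1)$.

*Inductive step.* Assume $\mathsf F(\theta)$.

- For $n\le B^{1-1/D}$, take $\mathcal A_n$ from $\mathsf F(\theta)$. These calls cost $\tilde O((B/n)n^{1+\theta})\le\tilde O(B^{1+\theta'})$.
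- For larger $n$, use Lemma 5 with budget $16n$, followed by ranking. These calls cost $\tilde O\big((B/n)(B^{1+1/D}+n^{1+\theta'})\big)\le\tilde O(B^{1+2/D}+B^{1+\theta'})$.

Therefore $\mathsf F(\theta)$ implies $\mathsf F(\max\{\theta(1-1/D),2/D\})$.

Choose $D\ge2/\gamma$. A constant number of steps gives $\mathsf F(\gamma)$. Estimate the listed coefficients by Lemma 5 and set all others to zero. This proves Theorem 1, with a $B$-cubical query set. ∎

## 5. Proof of Theorem 2

Put $\sigma=\sigma_k(f)$ and $g_0=0$. In round $\ell$, apply Theorem 1 to $f-g_\ell$, with fresh randomness, $B=40k$ and $\gamma=1/2$. Adding $\hat g_\ell$ to its output gives $z_\ell$ with
$$\|z_\ell-\hat f\|_\infty\le\|f-g_\ell\|_2/\sqrt{40k}.$$
Let $\hat g_{\ell+1}$ keep the $2k$ largest entries of $z_\ell$. By Lemma 2,
$$\|f-g_{\ell+1}\|_2^2\le\sigma^2+\tfrac14\|f-g_\ell\|_2^2.$$
Thus $\|f-g_\ell\|_2^2\le\frac43\sigma^2+4^{-\ell}\|f\|_2^2$, and $z_L$ satisfies (1) once $2^{-L}\le\eta$. Give each round failure probability $\delta/(L+1)$. All queries can be chosen in advance.

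It remains to evaluate the $2k$-sparse function $g_\ell$ at the query points. These lie in $\tilde O(1)$ cubes of size $\tilde O(k)$. Splitting its generators in half writes each cube as $U+U'$, with $|U|,|U'|=\tilde O(\sqrt k)$. The values
$$g_\ell(u+u')=\sum_\xi\big(\hat g_\ell(\xi)\chi_\xi(u)\big)\chi_\xi(u')$$
are the entries of a product of a $|U|\times2k$ and a $2k\times|U'|$ matrix. This costs $\tilde O(k^\tau)$, and it dominates the running time because $\tau>3/2$. ∎

The conditional quadratic lower bound in [BKM+] concerns evaluation on arbitrary point sets, so it does not apply to cubes.

## 6. Proof of Theorem 3

### 6.1 The decoder for part (a)

Put $\sigma=\sigma_k(f)$ and $\mu=\sigma/\sqrt k$. For a stage limit $L$, we obtain error
$$15\mu+35\cdot2^{-L}\|f\|_2.\tag{5}$$
Replacing $k$ by $225k$ and taking $2^L\ge35/\eta$ then gives (1). If the query count would exceed $N$, use the full FFT instead.

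Let $M=8\cdot10^8k$. Let $R$ be odd and a large constant multiple of $\log(N/\delta)$, and put $m=MR$. Query independent uniform points: $m$ *fitting points* $x_1,\dots,x_m$, and $R$ *streams* of $M$ points each. Write $\langle a,b\rangle_m=\frac1m\sum_ia_i\overline{b_i}$, and identify functions with their vectors of values at the fitting points.

For a function $g$, let $\tilde r$ be the vector of values of $f-g$ with its $R$ largest entries set to zero. Define
$$\rho(g)=\|\tilde r\|_m,\qquad\kappa_g(\xi)=\langle\tilde r,\chi_\xi\rangle_m.$$
Set $g_0=0$ and $\nu_\ell=2^{-\ell}\rho(0)$. If $\nu_0=0$, output zero. Otherwise, for $\ell=0,\dots,L$:

1. Put $b_\ell=\lfloor2\cdot10^4\rho(g_\ell)^2/\nu_\ell^2\rfloor$. Stop if the streams have fewer than $b_\ell$ unread points each.
2. Estimate all Fourier coefficients of $f-g_\ell$ by averaging over the next $b_\ell$ points of each stream. Let $z_\ell$ be $\hat g_\ell$ plus the median of the $R$ estimates. If $b_\ell=0$, put $z_\ell=\hat g_\ell$.
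3. Stop if $\ell\ge1$ and $\|z_\ell-z_{\ell-1}\|_\infty>6\nu_\ell$. Otherwise accept $z_\ell$.
4. Put $S_\ell=\{\xi:|z_\ell(\xi)|>3\nu_\ell\}$ and $\hat g_{\ell+1}=(\hat g_\ell+\kappa_{g_\ell})\mathbf 1_{S_\ell}$.

Output the last accepted vector. For $\eta=0$, take $L=\infty$; if the process never stops, output the limit, which exists by Step 3. A stage costs $O(R)$ FFTs, which gives the stated running time.

### 6.2 The fitting sample

Let $T$ index the $\min\{2k,N\}$ largest coefficients of $f$, so that $|\hat f|\le\mu$ outside $T$. Let $V$ be the span of these characters and $\Pi$ the orthogonal projection onto $V$. Put $f_0=f-\Pi f$, so $\|f_0\|_2\le\sigma$.

The trimmed norm $\rho$ may miss rare spikes in the noise, so we separate them out. Put $\Lambda=4\cdot10^4k$. Choose a decomposition $f=g^*+u+w$, with $g^*\in V$, that minimizes $\|u\|_2+\sqrt\Lambda\|w\|_1$. The minimum is at most $\sigma$.

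By duality, the minimum equals $\operatorname{Re}\langle u+w,\varphi\rangle$ for some $\varphi\perp V$ with $\|\varphi\|_2\le1$ and $\|\varphi\|_\infty\le\sqrt\Lambda$. Equality forces $u=\|u\|_2\varphi$ and $w\bar\varphi=\sqrt\Lambda|w|$. Consequently
$$u\perp V,\quad|u|\le\sqrt\Lambda\|u\|_2,\quad w\bar u\ge0,\quad\Pr(w\ne0)\le1/\Lambda,\quad\|w\|_1\le\mu/200.$$
The space $V'=V+\mathbb Cu$ has an orthonormal basis whose squared moduli sum pointwise to at most $2k+\Lambda\le2\Lambda$.

We use the matrix Chernoff bound [Tr] in this form. Take $m$ independent positive semidefinite $n\times n$ matrices with mean $I$ and norm at most $A$. For $0<\varepsilon<1$, their average is within $\varepsilon$ of $I$ except with probability $2ne^{-\varepsilon^2m/(3A)}$.

Except with probability $O(ke^{-R/6})$, the following three events hold.

- **(E1)** $|\langle h,h'\rangle_m-\langle h,h'\rangle|\le0.01\|h\|_2\|h'\|_2$ for all $h,h'\in V'$.
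- **(E2)** The set $J=\{i:w(x_i)\ne0\}$ has size at most $2m/\Lambda$.
- **(E3)** Some set $O$ of $R$ indices satisfies $\|f_0\mathbf 1_{O^c}\|_m\le\sqrt2\sigma$.

Events (E1) and (E2) follow from the matrix and scalar Chernoff bounds. Event (E3) is trivial if $\sigma=0$. Otherwise, the sum $\sum_i\min\{1,|f_0(x_i)|^2/(2M\sigma^2)\}$ has mean at most $R/2$, so it is at most $R$ except with probability $e^{-R/6}$. Take $O$ to index the $R$ largest values of $|f_0(x_i)|$.

Assume these events. The pointwise bounds give
$$\|h\mathbf 1_I\|_m\le0.01\|h\|_2\quad(h\in V',\ |I|\le R),\qquad\|v\mathbf 1_J\|_m\le0.01\|v\|_2\quad(v\in V).\tag{6}$$

**Lemma 6.** For every $g\in V$, with $v=\Pi f-g$ and $\rho=\rho(g)$:

- (i) $\rho\le2\|v\|_2+3\sigma$ and $\|v\|_2\le2\rho+4\sigma$;
- (ii) $\|\kappa_g\mathbf 1_T-\hat v\|_2\le\|v\|_2/20+3\sigma$;
- (iii) $\|f-g-w\|_2\le4\rho$.

*Proof.* Let $r=f-g=v+f_0$, and let $Z$ be the trimmed set. Then
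$$\tilde r-v=f_0\mathbf 1_{(O\cup Z)^c}+r\mathbf 1_{O\setminus Z}-v\mathbf 1_{O\cup Z}.$$
Since $|O|=|Z|$ and $Z$ indexes the largest entries of $r$,
$$\|r\mathbf 1_{O\setminus Z}\|_m\le\|r\mathbf 1_{Z\setminus O}\|_m\le0.01\|v\|_2+\sqrt2\sigma.$$
Hence $\|\tilde r-v\|_m\le0.03\|v\|_2+2\sqrt2\sigma$. With (E1), this gives (i). Pairing with unit vectors of $V$ and using (E1) again gives (ii).

For (iii), write $h=f-g-w=u+v'$ with $v'\in V$. Using $w\bar u\ge0$, (E1) and (6),
$$1.01\rho\|u\|_2\ge\operatorname{Re}\langle\tilde r,u\rangle_m\ge\operatorname{Re}\langle h\mathbf 1_{Z^c},u\rangle_m\ge\|u\|_2^2-0.02\|h\|_2\|u\|_2.$$
So $\|u\|_2\le1.01\rho+0.02\|h\|_2$. Outside $Z\cup J$ we have $v'=\tilde r-u$, and therefore
$$0.99\|v'\|_2\le\|v'\|_m\le\rho+1.01\|u\|_2+0.02\|v'\|_2.$$
Combining these, $\|h\|_2\le\|u\|_2+\|v'\|_2\le3.12\rho+0.05\|h\|_2$, which gives (iii). ∎

### 6.3 Proof of part (a)

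If $\nu_0=0$, then (iii) gives $f=w$, so $\|\hat f\|_\infty\le\mu$ and we are done. Assume $\nu_0>0$.

*Accuracy of a stage.* We claim that, except with probability $MN2^{-R}$, every stage that reaches Step 2 with $g_\ell\in V$ satisfies
$$\|z_\ell-\hat f\|_\infty\le\nu_\ell+\mu.\tag{7}$$
If $b_\ell=0$, the error is at most $4\rho(g_\ell)+\|w\|_1$ by (iii), and (7) follows. If $b_\ell\ge1$, the unread points are independent and uniform given the past. By (iii), each average has mean absolute error at most
$$4\rho(g_\ell)/\sqrt{b_\ell}+2\|w\|_1\le\nu_\ell/25+\mu/100.$$
Apply Markov's inequality and Lemma 1, noting that $16\sqrt2<25$. At most $M$ stages have $b_\ell\ge1$, so a union bound proves the claim.

*No early stop.* Let $\ell^*$ be the largest $\ell\le L$ with $\nu_\ell\ge\mu$, or $0$ if there is none. We show by induction that all stages up to $\ell^*$ are accepted and have $g_\ell\in V$. This is clear for stage $0$, so assume $\nu_0\ge\mu$.

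Consider an accepted stage $\ell\le\ell^*$ with $g_\ell\in V$. By (7), $|\hat f|>\mu$ on $S_\ell$, so $S_\ell\subseteq T$ and $g_{\ell+1}\in V$. Also $|\hat f|\le5\nu_\ell$ outside $S_\ell$. Put
$$a_\ell=\frac{\|\Pi f-g_\ell\|_2}{\nu_\ell},\qquad t_\ell^2=\sum_{\xi\in T,\ |\hat f(\xi)|\le5\nu_\ell}|\hat f(\xi)|^2.$$
Parts (i) and (ii) of Lemma 6 give
$$a_0\le6\sqrt k,\qquad a_{\ell+1}\le a_\ell/10+(6\sigma+2t_\ell)/\nu_\ell.$$
Summing geometric series, separately for each $\xi\in T$ in the second sum, gives
$$\sum_{\ell\le\ell^*}\frac{\sigma^2}{\nu_\ell^2}\le\frac{4k}3,\qquad\sum_{\ell\le\ell^*}\frac{t_\ell^2}{\nu_\ell^2}\le2k\cdot25\cdot\frac43.$$
Suppose all stages before some $n\le\ell^*$ have been accepted. The triangle inequality in $\ell_2$ gives
$$\Big(\sum_{\ell\le n}a_\ell^2\Big)^{1/2}\le\frac{10}9\Big(6+6\sqrt{4/3}+2\sqrt{200/3}\Big)\sqrt k\le33\sqrt k.\tag{8}$$
By (i), $\sum_{\ell\le n}b_\ell\le2\cdot10^4\cdot70^2k<M$, so Step 1 does not stop at stage $n$. By (7), $\|z_n-z_{n-1}\|_\infty\le2\nu_n+2\nu_{n-1}=6\nu_n$, so Step 3 does not stop either.

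*Conclusion.* Later accepted stages move the output by at most $\sum_{\ell>\ell^*}6\nu_\ell=6\nu_{\ell^*}$. The final error is therefore at most $7\nu_{\ell^*}+\mu$. We have $\nu_{\ell^*}\le\max\{2\mu,2^{-L}\nu_0\}$, and $\nu_0\le5\|f\|_2$ by (i). This proves (5). If $\mu=0$ and $L=\infty$, every stage is accepted and (7) shows that the limit is exact. ∎

### 6.4 Proof of part (b)

**Lemma 7.** For an integer $B\ge2$, one can list all $B$-heavy frequencies of a fixed function $r$, except with probability $B^{-2}$, using $O(B\log(BN))$ nonadaptive queries and time $B^{O(\log\log(4B))}(\log N)^{O(1)}$. If the $q_i$ are bounded, the time is $(B\log N)^{O(1)}$.

*Proof.* For the analysis, normalize $\|r\|_2=1$ and put $\nu=B^{-1/2}$.

*Isolation.* Let $s=\lceil\log_2(4\cdot10^4B^4)\rceil$, and draw independent uniform $y_1,\dots,y_s\in G$. For each $s$-tuple $\phi$ of $32s$-th roots of unity, put
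$$F_\phi(x)=\mathbb E_{\omega\in\{0,1\}^s}\ r\Big(x+\sum_i\omega_iy_i\Big)\prod_i\bar\phi_i^{\,\omega_i}.$$
The multiplier at a frequency $\xi'$ is $\prod_i(1+\chi_{\xi'}(y_i)\bar\phi_i)/2$.

Fix a heavy $\xi$, and let $\phi_i$ be a root nearest to $\chi_\xi(y_i)$. Its distance from $\chi_\xi(y_i)$ is at most $1/(10s)$, so the multiplier at $\xi$ has modulus at least $0.95$. At any $\xi'\ne\xi$, the factors are independent, with root mean square at most $2^{-1/2}+1/(20s)$. Their product has mean square at most $2^{1-s}$. By Markov's inequality, except with probability $B^{-3}/2$,
$$F_\phi=\alpha\chi_\xi+h,\qquad|\alpha|\ge0.95\nu,\qquad\|h\|_2\le\nu/100.\tag{9}$$

*Search.* For every tuple $\phi$, descend the tree $t=\lceil\log_2(B\log_2N)\rceil$ levels at a time. All tuples use the same queries. At a visited level $j$, draw a uniform $y\in G$ and $n=10^4B$ independent uniform pairs $(\omega,x)\in\{0,1\}^s\times G_j$. For each cell $c$ below a retained cell, compute
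$$Y_c=\frac1n\sum_{(\omega,x)}r\Big(y+\iota x+\sum_i\omega_iy_i\Big)\overline{\psi_c(x)}\prod_i\bar\phi_i^{\,\omega_i}.$$
Repeat independently $R'$ times, where $R'$ is odd and a large constant multiple of $t$. Retain the $n$ cells with the largest median of $|Y_c|$, as in [PGK]. Output all retained leaves, over all $\phi$.

Condition on $y_1,\dots,y_s$ satisfying (9), and consider that tuple $\phi$. We have $\mathbb E|Y_c-P_cF_\phi(y)|^2\le1/n=(\nu/100)^2$. Chebyshev's inequality and (3) give each of the following with probability at least $24/25$:

- If $\xi\in c$, then $|Y_c|\ge\nu/2$.
- If $\|P_cF_\phi\|_2\le\nu/100$, then $|Y_c|\le\nu/10$.

By (2), at most $n$ cells of the level have $\|P_cF_\phi\|_2>\nu/100$, and the cell of $\xi$ is one of them. By Lemma 1, that cell survives the level except with probability $n2^t2^{-R'}$. A union bound over the levels and the at most $B$ heavy frequencies gives the claimed failure probability.

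There are $O(1+(\log N)/t)\cdot R'n=O(B\log(BN))$ queries. The time is $(32s)^s(B\log N)^{O(1)}$. For bounded $q_i$, use roots of order $\operatorname{lcm}(q_i)$ instead. Then $\phi_i=\chi_\xi(y_i)$ exactly, and there are only $B^{O(1)}$ tuples. ∎

Now modify the decoder of §6.1. Whenever $b_\ell\ge1$, apply Lemma 7 to $f-g_\ell$ with $B=10^6k$, **using the same random choices at every stage**. Compute $z_\ell$ only on the returned list and the support of $\hat g_\ell$, and set it to zero elsewhere. Evaluate all sums directly. This gives the query and time bounds of (b).

Compare this with the original decoder, run on the same fitting points and streams. The original residuals do not depend on the randomness of Lemma 7. So that lemma succeeds on all the original residuals with $b_\ell\ge1$, except with probability $MB^{-2}<10^{-3}$.

By (8) and Lemma 6(i), we have $\|f-g_\ell\|_2\le34\sqrt k\max\{\nu_\ell,\mu\}$ for $\ell\le\ell^*$. Every omitted frequency therefore has $|\hat f(\xi)|\le\max\{\nu_\ell,\mu\}$, so (7) still holds. When $\nu_\ell\ge\mu$, (7) also shows that an omitted frequency is not in the original $S_\ell$.

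By induction, both decoders have the same $g_\ell$ for $\ell\le\ell^*$, and neither stops early. The conclusion of §6.3 applies unchanged. ∎

### 6.5 Proof of part (c)

We use a Gaussian testing argument in the style of [PW, HIKP]. Suppose an algorithm makes at most $n$ queries. Put
$$\lambda=\min\{N,\ln(N/\delta)\},\qquad\delta'=Ne^{-\lambda},\qquad k'=\min\{k,\lfloor N/\lambda\rfloor\},\qquad\alpha=7/\sqrt{k'}.$$
Then $\lambda\ge\ln40$ and $\delta\le\delta'\le1/10$.

Let $X$ have independent standard complex Gaussian values on $G$. Let $\mathbb P_*$ and $\mathbb P_\xi$ be the laws of the algorithm's transcript on inputs $X$ and $X+\alpha\chi_\xi$. We have
$$\Pr\big(\|\hat X\|_\infty>1/\sqrt{k'}\big)\le Ne^{-N/k'}\le\delta',\qquad\Pr(\|X\|_2>2)\le(2e^{-2})^N\le\delta'.$$
All these inputs have $\sigma_k\le\|X\|_2$. So, except with probability $3\delta'$, the output is within $3/\sqrt{k'}$ in $\ell_\infty$ of $0$ under $\mathbb P_*$, and of $\alpha\mathbf 1_{\{\xi\}}$ under $\mathbb P_\xi$.

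Let $\mathcal E_\xi$ be the event that $\xi$ is the only frequency with $|z(\xi)|>\alpha/2$. These events are disjoint and $\mathbb P_\xi(\mathcal E_\xi)\ge0.7$. Some $\xi$ has $\mathbb P_*(\mathcal E_\xi)\le3\delta'/N=3e^{-\lambda}$.

Each new query contributes $\alpha^2$ to the relative entropy, however its location is chosen. The chain rule and data processing give
$$\frac{49n}{k'}\ge\mathrm{KL}(\mathbb P_\xi\|\mathbb P_*)\ge0.7(\lambda-\ln3)-\ln2\ge0.3\lambda.$$
Since $k'\lambda\ge\frac12\min\{N,k\ln(N/\delta)\}$, the bound follows. ∎
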